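\documentclass[12pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{sectsty}
\allsectionsfont{\mdseries \centering \scshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\hat{\mathcal O}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\dlog}{d\log}

\begin{document}
\title{Strong Factorization of Birational Maps,\\ Local on One Side}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic 0. Varieties are integral and separated, and points are closed points. A {\it tower} over a nonsingular variety is a finite composition of blowups with nonsingular centers.

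Toroidalization was proposed in \cite{AKMW} as a way to approach Hironaka's strong factorization problem.

\begin{conjecture}\label{strong}
Let $X\dashrightarrow Y$ be a birational map of nonsingular complete varieties. Then there are towers $X'\to X$ and $Y'\to Y$ such that the induced map $X'\dashrightarrow Y'$ is an isomorphism.
\end{conjecture}

For surfaces this is classical. For projective 3-folds it was recently proved by Tschinkel and Zhang \cite{TZ}, using Cutkosky's toroidalization theorem \cite{C3}. In dimension at least 4 it is open even for toric varieties, where the equivariant version is Oda's conjecture.

Several weaker statements are known in all dimensions. One may allow blowups and blowdowns in any order \cite{AKMW,W1}. For toric varieties one may allow weighted blowups \cite{AP}. One may also fix a valuation. By Cutkosky \cite{C1} and Karu \cite{Ka}, who extended work of Christensen \cite{Ch}, there are then towers $X'$ and $Y'$ which agree at the center of that valuation. Both towers depend on the valuation, so this gives no single complete variety over $X$ and $Y$. To ask for one, we use the following notion.

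\begin{definition}
A birational morphism $Z\to Y$ of nonsingular varieties is {\it locally a tower} if every point of $Z$ has a Zariski open neighborhood which is isomorphic over $Y$ to an open subset of some tower over $Y$.
\end{definition}

Every local ring of such a $Z$ is obtained from the local ring of $Y$ below it by monoidal transforms.

\begin{question}\label{question}
Let $X\dashrightarrow Y$ be a birational map of nonsingular complete varieties.
\begin{enumerate}
\item Is it resolved by a nonsingular complete variety $Z$ such that $Z\to X$ and $Z\to Y$ are both locally towers?
\item Can $Z\to X$ moreover be taken to be a tower?
\end{enumerate}
\end{question}

To my knowledge the first part goes back to Christensen \cite{Ch}; see also \cite{C1}. We prove that {\it both parts have a positive answer in every dimension} (Theorem \ref{Final}). Conjecture \ref{strong} itself is not proved here, since our towers over $Y$ vary from one open subset of $Z$ to another.

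The proof needs toroidalization by towers. This was established for 3-folds by Cutkosky \cite{C2,C3}. For locally toroidal morphisms it is due to Hanumanthu \cite{Ha} when the target is a surface, and to Ahmadian \cite{Ah} in general. If arbitrary modifications are allowed, it is a theorem of Abramovich and Karu \cite{AK}. We prove the form that we need, for complete varieties of any dimension, as Theorem \ref{toroidalization}.\\

\noindent{\bf Outline of the argument:}

Sections 2, 3 and 4 reduce the problem to fans. Section 2 describes blowups which keep a morphism toroidal. Section 3 uses them to principalize ideals and differentials. We use logarithmic derivations, as do Abramovich, Temkin and W{\l}odarczyk \cite{ATW1,ATW2}, but we cannot extract roots of monomials as they do. Instead we prepare each center by blowups inside it, so that blowing it up raises no invariant (Lemma \ref{key}). The descent by maximal contact is Hironaka's, and the comparison of local choices by formal automorphisms follows \cite{W2}. In Section 4 we follow blowups of the target one at a time, as in \cite{Ha,Ah}.

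Sections 5 and 6 solve the problem for fans, independently of the earlier sections. The main new point is an approximation theorem (Theorem \ref{fine}). It implies that, after global blowups, every maximal cone has a vertex which is a very good Diophantine approximation to all points of that cone. This vertex can be extracted from the other side without losing any given point of the cone (Lemma \ref{route}). We then project along it and use induction on the dimension. Subtracting coordinates of equal sign and projecting along a common vertex are devices from \cite{Ch,Ka}; see also \cite{TZ}.

\section{Permissible Blowups}

A {\it pair} is a nonsingular variety $X$ with a simple normal crossing divisor $D_X$, its {\it boundary}. A {\it stratum} is an irreducible component of an intersection of boundary components. A {\it monomial} is a unit times a product of local equations of boundary components. A {\it Laurent monomial} is a quotient of monomials. We write $\Omega_X$ for the sheaf of logarithmic 1-forms, and $\cO_X(*D)$ for the sheaf of functions with poles along the boundary.

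A {\it possible center} is a nonsingular subvariety having normal crossings with $D_X$. It need not lie in $D_X$. When we blow it up, its preimage joins the boundary, even if the center is a divisor. Towers of pairs will always have possible centers. The blowup of a stratum does not change logarithmic forms.

We use two standard facts. Finitely many nonzero rational functions become Laurent monomials on some tower \cite{Hi}. An ideal locally generated by monomials becomes invertible after blowups of strata (see Lemma \ref{sign}).

A {\it morphism of pairs} is a dominant morphism $f:X\to T$ with $f^{-1}(D_T)\subset D_X$. It is {\it toroidal} if $f^*\Omega_T\to\Omega_X$ is injective on every fiber. In characteristic 0 this is equivalent to the usual definition by toric charts \cite{Kato}. We allow components of $D_X$ to dominate $T$.

In this section and the next, $X\to T$ is a toroidal morphism of complete pairs. The cokernel $\Omega_{X/T}$ is locally free, and $\cD$ denotes its dual. The derivations in $\cD$ preserve every module generated by Laurent monomials.

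Functions $x=(x_1,\dots,x_r)$ are {\it free} at $p$ if they vanish at $p$ and their differentials are independent in the fiber of $\Omega_{X/T}$ at $p$. A {\it slice} is a subscheme $H=V(x)$ of an open subset of $X$, with $x$ free at every point of $H$. It is nonsingular, transversal to the boundary, and toroidal over $T$. When we work on $H$, the letter $\cD$ refers to $H\to T$.

\begin{definition}
An ideal $K\subset\cO_X$ is {\it permissible} if at each point of $V(K)$ it has the form $(x_1,\dots,x_c,\mu)$, where $c\ge1$, the tuple $x$ is free, and $\mu$ is a monomial or 0.
\end{definition}

An irreducible component of $V(K)$ is locally $V(x,u)$, with $u$ a boundary equation dividing $\mu$, or $V(x)$ if $\mu=0$. So it is a possible center. Blow it up and divide $K$ by the exceptional ideal. Over this component the result is trivial, except on the strict transform of $V(x)$, where it is $(x/u,\mu/u)$. After finitely many repetitions it is trivial everywhere. We call this sequence the {\it tower of $K$}.

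\begin{lemma}\label{tower}
Let $X'\to X$ be the tower of a permissible ideal $K$. Then $X'\to T$ is toroidal, $E=K\cO_{X'}$ is locally generated by a monomial $e$, and $E\cD\subset\cD'$. If $x_1,\dots,x_r\in K$ are free at $p$, then over $p$ the $x_i/e$ define the strict transform of $V(x_1,\dots,x_r)$ and are free along it. If $\dim X=\dim T+1$, then $\Omega_{X'/T}=E^{-1}\Omega_{X/T}$.
\end{lemma}

\begin{proof}
Near $p\in V(K)$, add $V(x_1),\dots,V(x_c)$ to the boundary. The morphism to $T$ stays toroidal, since a lift of a derivation of $T$ can be corrected by $\cD$ so that it kills the $x_i$. Every center of the tower is now a stratum. So $\Omega_T$ injects on fibers into the logarithmic forms of $X'$ for the enlarged boundary, and hence into $\Omega_{X'}$.

Since $d\mu$ vanishes at $p$ in $\Omega_{X/T}$, any free tuple in $K$ can be taken as the beginning of $x_1,\dots,x_c$. The other assertions can be checked one blowup at a time. Let $e$ be a generator of the center which defines the exceptional divisor in a chart. For $g$ in the ideal of the center and $\delta\in\cD$, we have
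\[ e\delta(g/e)=\delta g-(g/e)\delta e. \]
This shows that $e\delta$ is regular and logarithmic, and that the $x_i/e$ are free. Finally, blowing up $V(x_1,u)$ or $V(x_1)$ multiplies the sheaf of logarithmic forms of top degree by $e^{-1}$.
\end{proof}

\begin{lemma}\label{base}
Let $T'\to T$ be the blowup of a possible center $Z$. There is a tower $X'\to X$ with a toroidal morphism $X'\to T'$, such that $\Omega_{X'/T'}$ is the pullback of $\Omega_{X/T}$.
\end{lemma}

\begin{proof}
Locally $I_Z=(s_1,\dots,s_a,t_1,\dots,t_b)$, where the $t_j$ are boundary equations and the $s_i$ are further parameters. Blow up strata of $X$ until, over $Z$, the $t_j$ generate an ideal $(\mu)$, with $\mu$ a monomial or 0. If $a=0$ we are done. Otherwise $I_Z\cO_X=(s,\mu)$ is permissible for $X\to{\rm Spec}\,k$. Its tower $X'$ maps to $T'$.

Add the $V(s_i)$ and their strict transforms to the boundaries of $T,X,T',X'$. Each added component of $T$ or $T'$ pulls back to the corresponding added divisor of $X$ or $X'$. By the residue sequences, $\Omega_{X/T}$ and $\Omega_{X'/T'}$ do not change. All centers are now strata, so $\Omega_{X'/T'}$ is the pullback of $\Omega_{X/T}$. In particular it is locally free, and $X'\to T'$ is toroidal.
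\end{proof}

\begin{definition}
A {\it permissible sequence} is a finite sequence of moves of the following types.
\begin{enumerate}
\item[(I)] Blow up a stratum of $X$.
\item[(II)] Blow up a possible center of $T$, and change $X$ as in Lemma \ref{base}.
\item[(III)] Pass to the tower of a permissible ideal.
\end{enumerate}
Moves of types (I) and (II) are {\it neutral}. The {\it exceptional ideal} of the sequence is the product of the pullbacks of the ideals used in its moves of type (III).
\end{definition}

Under a neutral move, $\cD$ pulls back to the new $\cD$. Slices pull back to slices, and permissible ideals to permissible ideals.

\begin{lemma}\label{lift}
Let $X\to Y$ be a morphism of pairs. Let $Y'\to Y$ be either the blowup of a stratum, or the tower of an ideal $K$, permissible over ${\rm Spec}\,k$, such that $K\cO_X$ is locally generated by monomials. After blowups of strata of $X$, there is a morphism of pairs to $Y'$.
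\end{lemma}

\begin{proof}
The ideal of each center is locally generated by boundary equations and, in the second case, by the current transform of $K$. Inductively, its pullback to $X$ is generated by monomials. So blowups of strata make it invertible.
\end{proof}

The {\it saturation} of a submodule of $\cO_H(*D)$ is the smallest $\cD$-stable submodule containing it.

\begin{lemma}\label{clean}
Let $H$ be a slice and $M\subset\cO_H(*D)$ a coherent submodule. After neutral moves, the saturation of $M$ is locally zero or generated by a Laurent monomial.
\end{lemma}

\begin{proof}
The conclusion is preserved by neutral moves, and a sum of monomial modules can be made principal. So we may assume that $H$ is affine and irreducible, and that $M=(f)$ with $f\ne0$ regular. We may also assume that $\Omega_{H/T}$ has a basis $\dlog w_1,\dots,\dlog w_l$, where the $w_i$ are monomials, possibly units.

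As $f$ is algebraic over $k(T)(w)$, there is an equation
\[ fg=P=\sum c_\alpha w^\alpha\ne0,\qquad g\in k(T)[w,f],\quad c_\alpha\in k(T). \]
By moves of type (II), make all nonzero coefficients of $g$ and $P$ Laurent monomials. The derivations dual to the $\dlog w_i$ show that the saturation of $P$ is generated by its terms. After moves of type (I), it is locally generated by one Laurent monomial $m$.

Locally write $f=m_1f'$ and $g=m_2g'$, where $m_1,m_2$ are Laurent monomials and $f',g'$ are regular and divisible by no boundary equation. The function $P/m$ has saturation $(1)$, so no boundary equation divides it. Hence it is a unit times $f'g'$. Therefore $f'$ has saturation $(1)$, and $f$ has saturation $(m_1)$.
\end{proof}

\section{Principalization}

Let $J\subset\cO_X$ be an ideal, and let $p\in V(J)$. Let $H,\tilde H$ be slices whose equations at $p$ lie in $J$. An isomorphism $\hO_{H,p}\to\hO_{\tilde H,p}$ over $T$ is {\it $J$-close} if it induces the identity of $\hO_{X,p}/J$ and multiplies each boundary equation by an element of $1+J$.

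\begin{lemma}\label{taylor}
Let $\xi,\tilde\xi$ be free tuples of equal length in $J\hO_{H,p}$. There is a $J$-close automorphism $\psi$ of $\hO_{H,p}$ with $\psi(\xi)=\tilde\xi$ and with the following property. If $M\subset\hO_{H,p}(*D)$ is finitely generated, $y\in\hO_{H,p}(*D)$, and $J\cD M+J\cD y\subset M$, then $\psi(M)=M$ and $\psi(y)-y\in M$.
\end{lemma}

\begin{proof}
The forms $\dlog w$, with $w$ a Laurent monomial, are Zariski dense in the fiber of $\Omega_{H/T}$. So we can choose forms $\dlog w_j$ which complete both $d\xi$ and $d\tilde\xi$ to bases. Let $\partial_i$ be dual to $d\xi_i$ in the first basis. These derivations commute, and
\[ \psi(f)=\sum_\alpha(\tilde\xi-\xi)^\alpha\,\partial^\alpha f/\alpha! \]
is a ring homomorphism over $T$. It is the identity modulo $J$, and it multiplies boundary equations by elements of $1+J$. It takes the first basis to the second. So it is bijective on the cotangent space, and is an automorphism. The Leibniz rule and induction give $J^j\cD^jM+J^j\cD^jy\subset M$ for all $j\ge1$. This proves the last assertion.
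\end{proof}

\begin{definition}
A {\it datum} of rank $r$ and type $\epsilon\in\{0,1\}$ consists of an ideal $J\subset\cO_X$ and finitely many {\it charts} $(H,M,y)$, subject to the following conditions.
\begin{enumerate}
\item The $H$ are slices of codimension $r$, with equations in $J$, which together cover $V(J)$.
\item $M$ is a coherent submodule, and $y$ is a section, of $\cO_H(*D)$. If $\epsilon=0$ then $y=0$.
\item For any two charts at $p\in V(J)$, there is a $J$-close isomorphism $\psi$ with $\psi(M)=\tilde M$ and $\psi(y)-\tilde y\in\tilde M$, after completion.
\end{enumerate}
\end{definition}

With $J=0$, an ideal $I$ gives the datum $(X,I,0)$ of type 0, and a section $y$ of $\cO_X(*D)$ gives the datum $(X,0,y)$ of type 1. Suppose instead that $J$ contains a free $r$-tuple at every point of $V(J)$. By Lemma \ref{taylor}, applied on $X$, the charts $(H,J\cO_H,0)$ then form a datum of rank $r$ and type 0. We denote it by $[J,r]$.

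In a chart, let $F^i$ be generated by $M$ and by the derivatives of orders $1,\dots,i$ of $y$ and of the sections of $M$. Put
\[ S=\bigcup_iF^i,\qquad \nu(p)=\min\{i:F^i_p=S_p\}\quad\text{for }p\in V(J). \]
The function $\nu$ is bounded, and it does not depend on the chart. The datum is {\it clean} if at every point of $V(J)$ the module $S$ is zero or generated by a Laurent monomial. By Lemma \ref{clean}, neutral moves make any datum clean. It is {\it resolved} if it is clean and $\nu\le\epsilon$ on $V(J)$.

A permissible sequence {\it lies in $J$} if each ideal used in a move of type (III) contains the current transform of $J$. Here the transform is $J'=E^{-1}J\cO_{X'}$, where $E$ is the exceptional ideal so far. We transform a datum along such a sequence by taking the strict transforms $H'$ and the pullbacks of $M$ and $y$.

The result is again a datum, because a $J$-close isomorphism $\psi$ extends to a $J'$-close one at each point of $V(J')$. Indeed, a neutral move adjoins Laurent monomials in boundary equations and functions from $T$, and $\psi$ multiplies these by elements of $1+J$. A single blowup in a move of type (III) adjoins quotients $g/e$, with $\psi(g)-g$ and $\psi(e)-e$ in $eJ'$. So $\psi(e)/e\in1+J'$ and $\psi(g/e)-g/e\in J'$.

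\begin{definition}
A permissible sequence lying in the ideal of a clean datum is {\it harmless} for it if the transform is clean and the following holds. Let $p'\in V(J')$ lie over $p$, and put $d=\max(\nu(p),\epsilon)$. Then $\nu(p')\le d$, and if $\nu(p')=d>\epsilon$ then
\begin{equation}\label{harmless}
(S^{-1}F^{d-1})\,\cO_{H',p'}\subset E\,(S')^{-1}(F')^{d-1}.
\end{equation}
\end{definition}

Neutral moves are harmless, and so are compositions of harmless sequences. A harmless sequence keeps a resolved datum resolved.

Let $A$ be a clean datum with ideal $J$. Let $K\supset J$ be permissible, with the same number $c$ of free generators at all points. In a chart of $A$, write locally $K\cO_H=(\xi,\mu)$ with $\xi$ free. Put $C=V(\xi)\subset H$, and
\[ M_i=\sum_{j\ge0}K^jF^{i+j}. \]
Then $K\cD M_i\subset M_i$ and $K\cD y\subset M_0$. A $J$-close isomorphism of charts preserves $K$ and the $M_i$. Composing it with an automorphism from Lemma \ref{taylor}, we see that
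\[ A_0:\ (C,M_0|_C,y|_C),\qquad A_i:\ (C,M_i|_C,0)\quad(1\le i\le\max\nu) \]
are data with ideal $K$ and rank $c$. We give $A_0$ the type of $A$, and the others type 0. These are the {\it coefficient data} of $A$ along $K$.

\begin{lemma}\label{key}
Let $X'\to X$ be a permissible sequence which lies in $K$, is harmless for $A$, and resolves all the coefficient data. Let $X''\to X'$ be the tower of the transform $K'$ of $K$. Follow it by neutral moves which make the transform of $A$ clean. Then the whole sequence is harmless for $A$.
\end{lemma}

\begin{proof}
We need only consider a point $p''\in V(J'')$ whose image $p'$ lies in $V(K')$. Let $p$ be its image in $X$, and put $d=\max(\nu(p),\epsilon)$.

Choose commuting $\partial_i\in\cD$ dual to the $d\xi_i$, as in Lemma \ref{taylor}. Their common kernel $R\subset\hO_{H,p}$ maps isomorphically onto $\hO_{C,p}$, and $\hO_{H,p}=R[[\xi]]$. The ring $R$ contains the functions from $T$ and, up to units, the boundary equations. We take $\mu\in R$, and write $f=\sum f_\alpha\xi^\alpha$ with $f_\alpha\in R(*D)$.

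The trace on $H$ of each center of $X'\to X$ is generated by elements of the current $R$ and, for moves of type (III), by the current $\xi$. At a point of the transform of $V(K)$, the exceptional equation can be taken from $R$. By induction,
\[ \hO_{H',p'}=R'[[\xi']],\qquad R\subset R'\cong\hO_{C',p'}, \]
where $\xi'$ is $\xi$ divided by a monomial of $R'$.

Let $\mathfrak a_i$ be the $R'$-module generated by $M_i|_C$. For $i\ge1$ it is zero or generated by a Laurent monomial, either because $A_i$ is resolved or because $M_i=S$. The same holds for the module $S$ of the transform of $A_0$, which we call $\mathfrak b$. As $A_0$ is resolved,
\[ \mathfrak b=\mathfrak a_0\ \text{ if }\epsilon=0,\qquad
\mathfrak b=\mathfrak a_0+\cD_{C'}\mathfrak a_0+\cD_{C'}y_0\ \text{ if }\epsilon=1. \]
From now on, extend all modules to $\hO_{H'',p''}$. There the exceptional ideal $E$ is generated by $\xi$ and $\mu$. We claim that
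\begin{equation}\label{Q}
Q:=\sum_{j\ge1}E^j\mathfrak a_j=\sum_{j\ge1}E^jF^j.
\end{equation}
If $f\in F^j$, then $f_\alpha\in\mathfrak a_{j+|\alpha|}$. This gives the inclusion $\supset$. In the same way, $f-f_0\in Q$ for $f\in M$ and for $f=y$. Conversely, $\mathfrak a_j$ is generated by the elements $\mu^lf_0$ with $f\in F^{j+l}$, and
\[ f_0=\sum_\alpha(-\xi)^\alpha\,\partial^\alpha f/\alpha!. \]
This gives the inclusion $\subset$, and also $\mathfrak a_0\subset M+Q$.

The modules $Q$ and $\mathfrak b+Q$ are generated by Laurent monomials, so they are $\cD''$-stable. We have $M\subset\mathfrak b+Q$. The restriction to $R'$ of a derivation in $\cD''$ is a linear combination of derivations in $\cD_{C'}$. Since $y-y_0\in Q$, it follows that $\cD''y\subset\mathfrak b+Q$. Hence $S''\subset\mathfrak b+Q$.

A derivation in $\cD_{C'}$ extends to $R'[[\xi']]$ by killing $\xi'$. The extension lifts to $\cD''$, because the centers of $H''\to H'$ become strata when the $V(\xi'_i)$ are added to the boundary. Apply these lifts to $\mathfrak a_0\subset M+Q$ and to $y_0\in y+Q$. We get $\mathfrak b\subset(F'')^\epsilon+Q$.

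The inclusion $E\cD\subset\cD''$ and the Leibniz rule give $E^jF^j\subset(F'')^j$. Also $F^j=S$ for $j\ge d$. Together with (\ref{Q}), these facts show that
\[ S''=(F'')^\epsilon+\sum_{j=1}^dE^jF^j=(F'')^d. \]
These equalities survive the final neutral moves, so $\nu\le d$ at the end. Suppose that $\nu=d>\epsilon$ there. The principal module $S''$ equals one of the summands above, and it is not $(F'')^{d-1}$. So $S''=E^dS$. Dividing the inclusion $E^{d-1}F^{d-1}\subset(F'')^{d-1}$ by $E^{d-1}S$ gives (\ref{harmless}).
\end{proof}

\begin{theorem}\label{principalization}
Let $A$ be a datum with ideal $J$. Let $\cL$ be a finite set of clean data whose ideals are contained in $J$. There is a permissible sequence lying in $J$ which resolves $A$ and is harmless for every member of $\cL$.
\end{theorem}

\begin{proof}
We use descending induction on the rank $r$ of $A$. If $r>\dim X-\dim T$, then $V(J)$ is empty. In general, make $A$ clean, and suppose that $d=\max\nu>\epsilon$. It is enough to lower $d$.

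In a chart of $A$, let $J_1$ be the preimage in $\cO_X$ of $J\cO_H+S^{-1}F^{d-1}$. Where $S=0$, and off $V(J)$, let $J_1=\cO_X$. Since the charts are $J$-close, this defines a global ideal $J_1\supset J$. Its zero set is the locus $\nu=d$. There $S^{-1}F^{d-1}$ contains an element with an invertible derivative, because $F^d=F^{d-1}+\cD F^{d-1}$. So $J_1$ contains a free $(r+1)$-tuple. Put $\cL_1=\cL\cup\{A\}$.

First resolve $[J_1,r+1]$ by induction, harmlessly for $\cL_1$. The transform $K$ of $J_1$ is now permissible, with $c=r+1$.

Next form the coefficient data along $K$ of all members of $\cL_1$, and make them clean. They have rank $r+1$. By induction, resolve them one at a time, harmlessly for $\cL_1$ and for each other.

Finally pass to the tower of the transform of $K$, and make $\cL_1$ clean. By Lemma \ref{key}, the whole sequence is harmless for $\cL_1$. Its exceptional ideal is $E=J_1\cO_{X'}$.

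Suppose that $A$ still has $\nu(p')=d$ at some $p'\in V(J')$. Then (\ref{harmless}) gives
\[ E\cO_{H',p'}=J_1\cO_{H',p'}\subset E\big(J'+(S')^{-1}(F')^{d-1}\big)\subset E\,\mathfrak m_{p'}. \]
This is impossible, so $d$ has dropped.
\end{proof}

\begin{remark}\label{insert}
In this construction we may insert any finite sequence of neutral moves before each move of type (III). Such moves are harmless, they keep permissible ideals permissible, and they preserve the hypotheses of Lemma \ref{key}.
\end{remark}

Apply the theorem to the data $(X,I,0)$ for the ideals of finitely many divisors. It shows that any finitely many nonzero rational functions become Laurent monomials after a permissible sequence.

\section{Toroidalization}

We use the following form of the weak toroidalization theorem \cite{AK}, \cite[Theorem 1.1]{ADK}. Let $X\to Y$ be a dominant morphism of varieties, and let $D\subset X$ be a proper closed subset. Then there are projective birational morphisms $\tilde X\to X$ and $\tilde Y\to Y$ from pairs, such that the induced map $\tilde X\to\tilde Y$ is a toroidal morphism and $D_{\tilde X}$ contains the preimage of $D$.

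\begin{lemma}\label{curve}
Let $X\stackrel{f}{\to}Y\to T$ be morphisms of complete pairs. Suppose that $X$ and $Y$ are toroidal over $T$, and that $\dim Y=\dim T+1$. Let $\cN\subset\cO_X$ be the ideal of coefficients of $f^*\Omega_{Y/T}\to\Omega_{X/T}$, and suppose that it is locally generated by a monomial. Then there are towers $X'\to X$ and $Y'\to Y$ such that $X'\to Y'$ is a toroidal morphism.
\end{lemma}

\begin{proof}
Take $\tilde X\to\tilde Y$ as above, with $D=D_X$. Choose a finite set $\Phi\subset k(Y)^*$ such that, near every point of $\tilde Y$, some of the $\dlog\phi$ with $\phi\in\Phi$ form a basis of $\Omega_{\tilde Y}$. Apply Theorem \ref{principalization} to $Y\to T$ to make all $\phi\in\Phi$ Laurent monomials. We follow each move on $X$ so as to keep the hypotheses of the lemma.

A neutral move is followed by neutral moves, using Lemmas \ref{base} and \ref{lift}. The ideal $\cN$ just pulls back.

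Consider a move of type (III), with ideal $K$. By neutral moves, make the saturation of $K\cO_X$ locally generated by a monomial $m$. The blowups of $T$ which this requires are lifted to $Y$ as well, as Remark \ref{insert} allows. Let $p\in X$ lie over a point where $K=(z,\mu)$ with $z$ free. There $dz$ generates $\Omega_{Y/T}$, so $\cD z=\cN$ and
\[ (m)=(z,\mu)+\cN. \]
If $z$ or $\mu$ generates $(m)$, then $K\cO_{X,p}=(m)$. Otherwise $\cN=(m)$, and $x=z/m$ and $\mu/m$ vanish at $p$. Then $x$ is free, since $dz/m=dx+x\,\dlog m$ does not vanish at $p$. Thus $K_X=m^{-1}K\cO_X$ is permissible.

Pass to the tower of $K_X$, and apply Lemma \ref{lift} to map to the tower of $K$. By Lemma \ref{tower}, the new $\cN$ is the pullback of $m^{-1}\cN$ away from $V(K_X)$. Over $V(K_X)$, let $e$ generate the pullback of $K_X$. Then the new $\Omega_{Y/T}$ pulls back to the module generated by $dz/(me)$. Choose $\delta\in\cD$ with $\delta z=m$. The derivation $e\delta$ lies in the new $\cD$ and has value 1 on this form. So the new $\cN$ is trivial there. Note also that $\cN$ stays trivial wherever it was trivial.

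Let $X'\to Y'\to T'$ be the final result. At each point of $X'$, either $\cN'$ is trivial, or only neutral moves have acted. In the second case $\Omega_{X'/T'}$ is the pullback of the original $\Omega_{X/T}$.

Suppose that the monomial ideal $\cN'$ vanishes on a divisor. Let $V$ be the local ring of this divisor, with parameter $t$. Each $\dlog\phi$ is a section of $\Omega_{Y'/T'}$. So
\[ \dlog\phi=t\eta_\phi+\theta_\phi,\qquad\eta_\phi\in\Omega_X\otimes V,\quad\theta_\phi\in\Omega_{k(T)}\otimes k(X). \]
The ring $V$ has a center on $\tilde X$, and $\Lambda=\Omega_{\tilde X}\otimes V$ contains $\Omega_X\otimes V$. Since $\tilde X\to\tilde Y$ is toroidal, some $\dim Y$ of the $\dlog\phi$ lie in $\Lambda$ and are independent modulo $t\Lambda$. The corresponding $\theta_\phi$ are then independent over $k(X)$. But they lie in a space of dimension $\dim Y-1$.

This contradiction shows that $\cN'=\cO_{X'}$. Hence $X'\to Y'$ is toroidal.
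\end{proof}

\begin{theorem}\label{toroidalization}
Let $f:X\dashrightarrow Y$ be a dominant rational map of complete pairs. There are towers $X'\to X$ and $Y'\to Y$ such that $f$ induces a toroidal morphism $X'\to Y'$.
\end{theorem}

\begin{proof}
We use induction on $m=\dim Y$. The case $m=0$ is trivial. Apply the induction hypothesis to a dominant rational map $Y\dashrightarrow\mathbb P^{m-1}$. After replacing $Y$ by a tower, we get a toroidal morphism $Y\to T$ with $\dim T=m-1$. Apply it again to $X\dashrightarrow T$, and lift the resulting tower over $T$ to $Y$ by Lemma \ref{base}. Now $X$ and $Y$ are both toroidal over $T$.

Choose a finite set $\Psi\subset k(Y)^*$ which contains:
\begin{itemize}
\item ratios of homogeneous coordinates of a projective birational model dominating $Y$;
\item local equations of the boundary components at every point of $Y$;
\item for every point of $Y$, a function $y$ such that $\dlog y$ generates $\Omega_{Y/T}$ there.
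\end{itemize}
By a permissible sequence for $X\to T$, make all members of $\Psi$ Laurent monomials. After further moves of type (I), $f$ is a morphism of pairs to $Y$. Next, by Theorem \ref{principalization}, resolve the data $(X,0,y)$ for $y\in\Psi$ one at a time, harmlessly for those already resolved. Then the coefficients of each $\dlog y$ in $\Omega_{X/T}$ generate an ideal which is zero or locally generated by a monomial.

Lift the blowups of $T$ made in these steps to $Y$, and restore the morphism $f$ by Lemma \ref{lift}. These moves are neutral for $X$ and for $Y$. So $\cN$ is locally generated by a monomial, and Lemma \ref{curve} applies.
\end{proof}

\section{Approximation}

All fans are finite and nonsingular. Their {\it vertices} are the primitive generators of their rays, and their {\it edges} are their 2-dimensional cones. To {\it bisect} an edge $(u,w)$ is to make the star subdivision at $u+w$. This corresponds to blowing up a stratum of codimension 2. By a {\it refinement} we always mean the result of finitely many bisections. A refinement of a subfan extends to the whole fan. The first lemma is due to De Concini and Procesi \cite{DP}, and it holds equally for cone complexes.

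\begin{lemma}\label{sign}
Let $m$ be an integral function which is linear on each cone of a fan. In some refinement, no cone contains vectors on which $m$ has opposite signs.
\end{lemma}

\begin{proof}
Consider the edges $(u,w)$ with $m(u)m(w)<0$, labeled so that $|m(u)|\ge|m(w)|$. Bisect one for which $(|m(u)|,|m(w)|)$ is lexicographically largest. Every new edge with opposite signs has a smaller first entry, so the process stops.
\end{proof}

For the rest of this section, fans are supported in $\sigma=\mathbb R^n_{\ge0}$, with lattice $\mathbb Z^n$. Let $h$ be the sum of the coordinates, and let $\|\cdot\|$ be the Euclidean norm. Put $[u,w]=h(w)u-h(u)w$. This is bilinear and alternating, and
\begin{equation}\label{jacobi}
h(w)[a,u]-h(u)[a,w]=-h(a)[u,w].
\end{equation}

\begin{definition}
Let $\kappa>0$. A fan is {\it $\kappa$-fine} if every edge $(u,w)$ satisfies
\[ \|[u,w]\|\le\kappa\,(h(u)+h(w))/2. \]
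A {\it $\kappa$-marking} of a fan is a set of vertices, containing exactly one vertex of each maximal cone, such that every edge $(a,u)$ with $a$ marked satisfies
\[ h(u)\ge h(a),\qquad\|[a,u]\|\le\kappa\,h(u). \]
The cones with no marked vertex form the {\it unmarked subfan}.
\end{definition}

A $\kappa$-marking remains a $\kappa$-marking when the unmarked subfan is refined, because each new neighbor of a marked vertex is a sum of old neighbors.

\begin{lemma}\label{mark}
There is a constant $\theta<1$, depending only on $n$, such that every $\kappa$-fine fan has a refinement with a $\theta\kappa$-marking.
\end{lemma}

\begin{proof}
Bisect all the original edges $(u,w)$, in nonincreasing order of
\[ \|[u,w]\|+\kappa\,(h(u)+h(w)), \]
and mark the original vertices. A bisection leaves one endpoint of the edge in each new maximal cone, and at the end no original edge remains. So every maximal cone has exactly one marked vertex.

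An edge at a marked vertex $a$ has the form $(a,u+w)$, and it appeared when $(u,w)$ was bisected. If $a\in\{u,w\}$, the required inequalities hold for any $\theta\ge1/2$. Otherwise $(a,u)$ and $(a,w)$ were edges which had not yet been bisected. Put $s=h(u)+h(w)$, and
\[ (p,q,t)=\frac{(h(u),h(w),h(a))}{s},\qquad(A,B,C)=\frac{([a,u],[a,w],[u,w])}{\kappa s}. \]
Then $p,q,t\ge0$ and $p+q=1$. Fineness, the chosen order, and (\ref{jacobi}) give
\begin{gather*}
\|A\|\le(t+p)/2,\qquad\|B\|\le(t+q)/2,\qquad\|C\|\le1/2,\\
\|A\|+t\le\|C\|+q,\qquad\|B\|+t\le\|C\|+p,\qquad qA-pB=-tC.
\end{gather*}
Hence $\|A\|+\|B\|\le\min(t+1/2,\,2-2t)$. In particular $t\le1$, which says that $h(a)\le h(u+w)$.

These conditions define a compact set of tuples $(p,q,t,A,B,C)$. So it suffices to show that $\|A+B\|<1$ on this set. If not, then $t=1/2$ and all five inequalities are equalities. Thus $q=\|A\|=1/4+p/2$, and so
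\[ p=q=\|A\|=\|B\|=\|C\|=1/2. \]
Since the norm is Euclidean, $\|A+B\|\ge1$ forces $A=B$. This contradicts $A-B=-C\ne0$.
\end{proof}

\begin{theorem}\label{fine}
For every $\varepsilon>0$, every fan supported in $\sigma$ has an $\varepsilon$-fine refinement.
\end{theorem}

\begin{proof}
We use induction on the dimension of the fan. In dimension at most 1 there are no edges. Every fan is $\kappa$-fine for some $\kappa$. So it is enough to pass from a $\kappa$-fine fan to a $\frac{1+\theta}{2}\kappa$-fine refinement.

By Lemma \ref{mark}, refine the fan so that it has a $\theta\kappa$-marking. Choose $\eta>0$ such that $(1+h(a))\eta\le\frac{1-\theta}{2}\kappa$ for all marked $a$. The unmarked subfan $L$ has smaller dimension, so by induction we may refine it until it is $\eta$-fine.

Fix a marked vertex $a$. For each neighbor $u$ of $a$ and each $i=1,\dots,h(u)$, bisect the edge $(a,u+(i-1)a)$ at time $(i-\frac12)/h(u)$. Break ties arbitrarily. Throughout the process, the link of $a$ is the original link with each vertex $u$ replaced by some $u+j_ua$. At time $\tau\le1$ we have
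\begin{equation}\label{round}
|j_u-\tau h(u)|\le1/2.
\end{equation}
Do this for every marked vertex. These processes do not interfere with each other, and they leave $L$ unchanged.

The edges of the result which are not in $L$ are of three kinds. The first two are $(a,u+h(u)a)$ and $(u+ja,u+(j+1)a)$. Their brackets are $\pm[a,u]$, of norm at most $\theta\kappa h(u)$. The values of $h$ at their endpoints add up to at least $2h(u)$. So they satisfy the inequality for $\theta\kappa$-fineness.

The third kind is $(u+ja,w+la)$, where $(u,w)$ is an edge of $L$ in the link of $a$, and $j=j_u$, $l=j_w$ at a common time. By (\ref{round}),
\[ |jh(w)-lh(u)|\le(h(u)+h(w))/2. \]
By (\ref{jacobi}),
\[ [u+ja,w+la]=\Big(1+\frac{jh(a)}{h(u)}\Big)[u,w]+\frac{jh(w)-lh(u)}{h(u)}\,[a,u]. \]
Since $j\le h(u)$, the norm of this vector is at most
\[ \big((1+h(a))\eta+\theta\kappa\big)\frac{h(u)+h(w)}{2}\le\frac{1+\theta}{2}\,\kappa\,\frac{h(u+ja)+h(w+la)}{2}.\qedhere \]
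\end{proof}

\section{Factorization}

Bisecting an edge of a single $n$-dimensional cone cuts it into two {\it halves}. If $m_1,\dots,m_n$ is the basis dual to its vertices, the dual basis of a half is obtained by replacing some $m_i$ by $m_i-m_j$. A cone {\it descends} from $\rho$ if it is obtained from $\rho$ by passing to a half finitely many times. We keep the notation $\sigma,h$ of Section 5.

\begin{lemma}\label{route}
Let $\tau\subset\sigma$ be a nonsingular $n$-dimensional cone with a vertex $a$. Suppose that its other vertices $u$ satisfy $h(u)\ge h(a)$ and $\|[a,u]\|<h(u)$. Then $\tau$ is covered by finitely many cones which descend from $\sigma$ and have $a$ as a vertex.
\end{lemma}

\begin{proof}
Let $x\in\tau$ with $h(x)=h(a)$. By compactness, it is enough to cover a neighborhood of $x$ in $\sigma$. We have $[a,x]=h(a)(a-x)$ and $\|[a,x]\|<h(x)$. So $\|x-a\|<1$.

Let $\rho$ descend from $\sigma$, with vertices $g_i$ and dual basis $m_i$. Put $e_i=m_i(x-a)$. Call $\rho$ {\it suitable} if $x\in\rho$ and $|e_i|<1$ for all $i$. Then the integers $m_i(a)$ are greater than $-1$, so they are nonnegative. The cone $\sigma$ is suitable.

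We show that, for suitable $\rho$, a neighborhood of $x$ in $\rho$ is covered by finitely many cones which descend from $\rho$ and have $a$ as a vertex. We use induction on $\sum m_i(a)$. Note that, in any bisection, the halves containing $x$ cover a neighborhood of $x$ in $\rho$. If only one $m_i(a)$ is positive, then $a$ is already a vertex.

\smallskip
\noindent{\bf Case 1.} There are $i\ne j$ with $m_i(a),m_j(a)>0$ and $e_ie_j\ge0$.

Bisect $(g_i,g_j)$. Since $|e_i-e_j|<1$, every half containing $x$ is suitable, and its sum is smaller.

\smallskip
If Case 1 fails, then exactly two of the $m_i(a)$ are positive. We may assume that these are the first two, and that $e_1>0>e_2$.

\smallskip
\noindent{\bf Case 2.} $m_l(x)>0$ for some $l\ge3$.

Here $0<e_l=m_l(x)<1<m_1(x)$. Bisect $(g_1,g_l)$. Only the half with coordinate $m_1-m_l$ contains $x$. It is suitable, the $m_i(a)$ are unchanged, and $e_1$ has dropped by $e_l$. After finitely many repetitions $e_1\le0$, and Case 1 applies.

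\smallskip
\noindent{\bf Case 3.} $x$ lies on the edge $(g_1,g_2)$.

Repeatedly bisect the edge which has $a$ in its relative interior. By the Euclidean algorithm, $a$ eventually becomes a vertex. Each vertex $g$ introduced before $a$ has $h(g)<h(a)$. But every nonzero lattice point of $\tau$ has $h\ge h(a)$. So the segment from $a$ to $x$, which lies in $\tau$, misses the ray of $g$. Hence at each step before the last, $x$ lies only in the half containing $a$. At the last step both halves have $a$ as a vertex.
\end{proof}

\begin{theorem}\label{fans}
Let $\sigma$ be a nonsingular $n$-dimensional cone. Let $\Delta$ be a fan supported in $\sigma$, all of whose maximal cones have dimension $n$. Then $\Delta$ has a refinement whose maximal cones all descend from $\sigma$.
\end{theorem}

\begin{proof}
The conclusion is preserved by further refinement. We use induction on $n$, the case $n=1$ being trivial. Choose coordinates in which $\sigma=\mathbb R^n_{\ge0}$.

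By Theorem \ref{fine} and Lemma \ref{mark}, we may assume that $\Delta$ has a $\frac12$-marking. By Lemma \ref{route}, the star of each marked vertex $a$ is covered by a finite set $\mathcal R(a)$ of cones which descend from $\sigma$ and have $a$ as a vertex. From now on we refine only the unmarked subfan $L$. The maximal cones of $\Delta$ then always have the form $\langle a,G\rangle$, with $a$ marked and $G\in L$.

Apply Lemma \ref{sign} to $L$ and to the dual bases of all cones in the sets $\mathcal R(a)$. Afterwards, if $\rho\in\mathcal R(a)$ contains a relative interior point of a cone $G\in L$, it contains $G$. So each maximal cone $\langle a,G\rangle$ lies in some $\rho\in\mathcal R(a)$.

Fix $a$ and $\rho\in\mathcal R(a)$, and let a bar denote the image modulo $a$. The cones $\bar G$, for the maximal cones $\langle a,G\rangle\subset\rho$, form a fan in the nonsingular cone $\bar\rho$, with lattice $\mathbb Z^n/\mathbb Za$. Bisections of this fan are induced by bisections of $L$. By induction we can arrange that all these $\bar G$ descend from $\bar\rho$. Do this for each of the finitely many pairs $(a,\rho)$ in turn.

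Now let $\langle a,G\rangle$ be a maximal cone, and let $u_1,\dots,u_{n-1}$ be the vertices of $G$. There is $\rho\in\mathcal R(a)$ such that $G\subset\rho$ and $\bar G$ descends from $\bar\rho$. Make the same bisections in the facet of $\rho$ opposite to $a$. This shows that
\[ \rho'=\{x\in\rho:\bar x\in\bar G\} \]
descends from $\rho$. Its vertices are $a,g_1,\dots,g_{n-1}$, with $\bar g_i=\bar u_i$. Since $u_i\in\rho'$, we have $u_i=g_i+l_ia$ with integers $l_i\ge0$. Replacing $g_i$ by $g_i+a$ is passage to a half. So $\langle a,G\rangle$ descends from $\rho'$, and hence from $\sigma$.
\end{proof}

We can now answer Question \ref{question}.

\begin{theorem}\label{Final}
Let $X\dashrightarrow Y$ be a birational map of nonsingular complete varieties over $k$, of any dimension. There is a tower $X'\to X$ such that the induced map $X'\to Y$ is a morphism and is locally a tower. That is, there are towers $Y_1,\dots,Y_r$ over $Y$ and an open covering $\{U_1,\dots,U_r\}$ of $X'$, such that each induced map $U_i\to Y_i$ is an open immersion.
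\end{theorem}

\begin{proof}
By Theorem \ref{toroidalization}, we may assume that the map is a toroidal morphism of pairs $f:X\to Y$. Then $f^*\Omega_Y=\Omega_X$, so
\[ K_X+D_X=f^*(K_Y+D_Y). \]
Let $\Delta$ and $\Sigma$ be the cone complexes of $X$ and $Y$ \cite{KKMS}. The morphism $f$ induces a map $\Delta\to\Sigma$ which is integral and linear on each cone. The primitive lattice points of the complex of a pair correspond to the divisorial valuations of log discrepancy zero. These valuations are the same for $X$ and $Y$. So $\Delta\to\Sigma$ is bijective on lattice points, and it identifies $\Delta$ with a nonsingular subdivision of $\Sigma$.

For each cone $\sigma\in\Sigma$ in turn, apply Theorem \ref{fans} to the current subdivision of $\sigma$. Each bisection is the blowup of a stratum. We obtain a tower $X'\to X$ with complex $\Delta'$. Every cone of $\Delta'$ which has full dimension in some $\sigma\in\Sigma$ descends from $\sigma$.

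Let $p\in X'$, and let $\delta\in\Delta'$ be the cone of the smallest stratum through $p$ (the zero cone if $p$ is not on the boundary). Let $\sigma$ be the smallest cone of $\Sigma$ containing $\delta$. Then $\delta$ is a face of a cone $\tau$ which descends from $\sigma$. Make the bisections leading from $\sigma$ to $\tau$ in the whole complex $\Sigma$. This gives a tower $Y_p\to Y$ whose complex contains $\delta$.

At each step $\delta$ lies in a single cone. So if the center passes through the image of $p$, one of its two equations divides the other in $\cO_{X',p}$. Hence the induced map $g:X'\dashrightarrow Y_p$ is a morphism near $p$. The cone of $g(p)$ is again $\delta$, so $g^*D_{Y_p}=D_{X'}$ near $p$. Only strata have been blown up on either side, so $K_{X'}+D_{X'}=g^*(K_{Y_p}+D_{Y_p})$ there.

Thus the Jacobian of $g$ is a unit at $p$. Being birational and \'etale near $p$, the map $g$ is an open immersion near $p$, by Zariski's main theorem. Finitely many of these neighborhoods cover $X'$.
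\end{proof}

\begin{remark}
For a proper toric birational map of nonsingular toric varieties, Lemma \ref{sign} takes the place of Theorem \ref{toroidalization}. So in that case Theorem \ref{Final} holds in every characteristic, with all centers invariant and of codimension 2.
\end{remark}

\end{document}
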